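\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Universal dynamics for forced-damped KdV]{Strange attractors and universal dynamics for forced and weakly damped KdV on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the forced and weakly damped Korteweg--de Vries equation on the torus, with mean-zero data and a time-independent force. For every value of the damping parameter $\gamma$ we prove that every smooth flow on a closed manifold occurs, up to an arbitrarily small perturbation and a constant change of time scale, on an exponentially attracting invariant manifold of the equation. The only parameter is the force. It can be taken from an open subset of the mean-zero $L^2$ functions, and its norm grows at most like a power of $\log(1/\gamma)$ as $\gamma\to0$. As a corollary, the equation has strange attractors of arbitrarily large dimension with open basins in $L^2$.
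\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the dynamics on the attractor of the forced and weakly damped Korteweg--de Vries (KdV) equation
\begin{align}\label{eq:kdv}
&u_t+u_{xxx}+\gamma u+uu_x=f,\qquad x\in\T=\R/2\pi\mathbb Z,\\
&u(\cdot,0)=u_0\in\dot L^2:=\Big\{v\in L^2(\T):\int_\T v\,dx=0\Big\}.\nonumber
\end{align}
Here $\gamma>0$, the force $f\in\dot L^2$ does not depend on time, and the data are real valued. The method of Bourgain \cite{Bou} and the energy inequality give a global solution $u(t)=U(t)u_0$. The semigroup $U(t)$ has a compact global attractor $\mathcal A\subset\dot L^2$, see \cite{Gou,ET}.

Much is known about the size and the regularity of $\mathcal A$, but very little about the motion on it. The computations of Cabral and Rosa \cite{CR} indicate that this motion becomes chaotic when the damping is lowered. To our knowledge, chaos has not been proved for any choice of $\gamma$ and $f$. Our main result shows that \eqref{eq:kdv} reproduces every finite dimensional dynamics, however weak the damping is.

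\begin{theorem}\label{thm:main}
Let $X$ be a smooth vector field on a closed manifold $M$, let $r\geq1$ be an integer and let $\eps>0$. For every $\gamma>0$ there are a number $\varsigma>0$ and a nonempty open set $\mathcal F\subset\dot L^2$ with the following properties.

{\rm (a)} For each $f\in\mathcal F$ there are a $C^{r+1}$ embedding $\iota:M\to\dot L^2$ and a vector field $X_f$ on $M$ such that $\|X_f-X\|_{C^r}<\eps$ and
$$U(t)\circ\iota=\iota\circ\exp(\varsigma tX_f),\qquad t\geq0.$$

{\rm (b)} The manifold $\cM=\iota(M)$ attracts exponentially. More precisely, there are constants $C,c>0$ and a neighborhood $\mathcal O$ of $\cM$ in $\dot L^2$ such that for each $u_0\in\mathcal O$ there is $u_1\in\cM$ with
$$\|U(t)u_0-U(t)u_1\|_{L^2}\leq Ce^{-ct}\dist(u_0,\cM),\qquad t\geq0.$$

{\rm (c)} If $\gamma\leq1$, then $\|f\|_{L^2}\leq C(M,X,r,\eps)\log^9(2/\gamma)$ for all $f\in\mathcal F$.
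\end{theorem}

Since $\cM$ is compact and invariant, it lies in $\mathcal A$. Any behavior of a smooth flow which survives small perturbations is therefore present in the global attractor for suitable forces. For hyperbolic attractors this gives the following.

\begin{corollary}\label{cor:chaos}
Let $\gamma>0$ and let $\Sigma$ be a hyperbolic attractor of a smooth flow on a closed manifold. There is a nonempty open set of forces, containing trigonometric polynomials, for which \eqref{eq:kdv} has an asymptotically stable compact invariant set in $\dot L^2$ that is orbit equivalent to $\Sigma$.

In particular, for each $m\geq3$ there are such forces for which $\mathcal A$ contains an asymptotically stable manifold of dimension $m$ carrying a transitive Anosov flow. For these forces $U(t)$ has positive topological entropy on $\mathcal A$ and infinitely many periodic orbits.
\end{corollary}

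The manifold $M$ need not be connected, so any finite number of prescribed hyperbolic attractors can coexist for one force.

We next compare these statements with earlier work. Ghidaglia \cite{Ghi} constructed the attractor for smooth data and showed that its dimension is finite. Goubet constructed it in $\dot L^2$, showed that it is compact in $H^3$ \cite{Gou}, and later proved that it consists of analytic functions when $f$ is analytic \cite{Gou2}. Erdo\u gan and Tzirakis \cite{ET} obtained it from a nonlinear smoothing estimate, together with a bound in $H^s$, $s<1$, in terms of $s$, $\gamma$ and $\|f\|_{L^2}$. The phase space was enlarged to negative Sobolev spaces in \cite{Tsu,LW,Yang}, and recently Shan \cite{Shan} reached $H^{-1}$ in the framework of multivalued semiflows. Jolly, Sadigov and Titi \cite{JST} embedded the attractor in a determining form. All of these results limit the size or the complexity of $\mathcal A$. Theorem~\ref{thm:main} shows that no restriction on the type of robust finite dimensional dynamics can be added to them.

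The idea of realizing arbitrary vector fields on invariant manifolds of a PDE is due to Pol\'a\v cik \cite{Pol}, see also \cite{DP}. Vakulenko \cite{Vak1,Vak2} carried it out for convection models with adjustable data. These equations are parabolic and have at least two space variables. For damped wave equations, Turaev and Zelik \cite{TZ} produced invariant tori of high dimension by perturbing the nonlinearity. Horseshoes have also been found in particular equations: see \cite{Li} for perturbed Schr\"odinger equations, and \cite{WZ,Cad} for computer-assisted proofs for the Kuramoto--Sivashinsky and Navier--Stokes equations.

The usual realization argument starts from a steady state whose linearization has a large kernel and is otherwise stable. Two features of \eqref{eq:kdv} stand in its way. First, the linearization is an ordinary differential operator of order three, so its kernel has dimension at most three. Second, the equation is a damped Hamiltonian system. High frequencies decay no faster than low ones, and all of them must be kept stable by a force that does not depend on $t$.

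\medskip
\noindent{\bf Remark.} The forces in Theorem~\ref{thm:main} depend on $X$ and $\gamma$, and $\cM$ is a proper subset of $\mathcal A$. The theorem does not decide whether a force given in advance, such as those used in \cite{CR}, produces chaos.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
Any smooth mean-zero function $V$ is a steady state for a suitable force. We take $V\approx-K^2$ on most of the circle, with $K$ large, and insert finitely many wells of width $1/K$. The wells are tuned so that the linearization has an approximate kernel of any prescribed dimension, with errors of size $e^{-cK}$. All other constants in the problem grow at most polynomially in $K$. Hence we can build an invariant manifold at a polynomially small amplitude, where the approximate kernel behaves like an exact one.

Such a potential has a large negative mean. We restore the mean by adding a narrow soliton of the Sawada--Kotera equation \cite{SK}, whose Lax operator $\partial_x^3+V\partial_x$ is the adjoint of linearized KdV. This soliton creates two directions of negative energy, and they are exactly accounted for by an explicit pair of imaginary eigenvalues. A count of negative directions, in the spirit of the Krein signature theory \cite{KKS}, then shows that all the remaining modes decay.

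The reduced equation is far from a general quadratic system: each variable is coupled only to its two neighbors on a ring. We prove that these rings are nevertheless universal. Following Takens \cite{Tak}, we embed the given flow in a scalar equation of high order, and we make the embedded manifold attracting by a Gramian feedback of the type used in \cite{Kom}. We then view a ring as a chain of nonlinear filters closed by a feedback. Taking commutators of filters, as in geometric control theory, we show that such chains generate every scalar equation.

\subsection{Notation}
We write $\|\cdot\|$ for the $L^2(\T)$ norm and $\la v,w\ra=\int_\T vw\,dx$ for the bilinear pairing. The space $\dot H^s$ consists of the mean-zero elements of $H^s(\T)$. The data $M,X,r,\eps$ are fixed throughout, and $k=r+1$. We also fix $\gamma_0\geq1$ and assume $0<\gamma\leq\gamma_0$. The constants $c,C>0$, and those implied by $\lesssim$ and $O(\cdot)$, may change from line to line. Unless we say otherwise they do not depend on $\gamma$ or on the parameters $K_0$, $K$, $\delta$ introduced below.

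\section{Well-posedness and normally attracting manifolds}\label{sec:prelim}
We need the local theory in the following quantitative form.

\begin{lemma}\label{lem:local}
Let $\varrho\geq2$, and let $u_0,f$ be complex valued mean-zero functions with $\|u_0\|,\|f\|<\varrho$. Then \eqref{eq:kdv} has a solution $u\in C([0,\varrho^{-C}];L^2)$ such that $\|u(t)\|\leq C\varrho$ and $u(t)$ is a holomorphic function of $(u_0,f)$. For real data $u(t)=U(t)u_0$.
\end{lemma}
\begin{proof}
We use the estimates of \cite{Bou,CKSTT}, as collected in \cite[Section 2]{ET}. On the Bourgain space $Y^0_\tau\subset C([0,\tau];L^2)$, the Duhamel map has the form $u\mapsto \ell_0(u_0,f)+\ell_1u+\ell_2(u,u)$. Here $\ell_0$ is linear and bounded, and the linear map $\ell_1$ and the bilinear map $\ell_2$ have norms $O(\tau^c)$. These estimates do not use that the functions are real valued. For $\tau=\varrho^{-C}$ the map is a contraction on a ball of radius $C\varrho$. The Picard iterates are polynomials in $(u_0,f)$ and converge uniformly, so the limit is holomorphic.
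\end{proof}

\begin{defin}\label{def:na}
Let $Y$ be a $C^k$ vector field on an open subset of $\R^n$, with flow $\varphi_s$. A closed invariant $C^k$ submanifold $N$ is normally attracting if there are $C$ and $0<k\alpha<\beta$ such that $\|D\varphi_s|_{TN}\|\leq Ce^{\alpha|s|}$ for all $s$, and the map induced by $D\varphi_s$ on the normal bundle $\R^n/TN$ has norm at most $Ce^{-\beta s}$ for $s\geq0$.

We say that $Y$ realizes $X$ if it has a normally attracting manifold $N$ and there is a $C^k$ diffeomorphism $\Gamma:M\to N$ with $\|\Gamma^*Y-X\|_{C^r}<\eps$.
\end{defin}

We quote two classical results.

\medskip
\noindent{\bf Theorem A} (\cite{Fen1}, \cite[Theorem 4.1]{HPS}). {\it Let $N$ be normally attracting for $Y$. Every vector field sufficiently $C^k$ close to $Y$ near $N$ has a normally attracting manifold which is the image of $N$ under a $C^k$ embedding. This embedding tends to the inclusion in $C^k$ as the perturbation tends to zero. For fixed $s_0>0$, the analogous statement holds for diffeomorphisms $C^k$ close to $\varphi_{s_0}$.}

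\medskip
\noindent{\bf Theorem B} (\cite{Fen2}). {\it Consider a smooth system $\dot z=F(z,v)$, $\epsilon\dot v=G(z,v)$. Suppose that, for $z$ near a compact set, $G(z,v_0(z))=0$ and the eigenvalues of $\partial_vG(z,v_0(z))$ have negative real parts. Then for small $\epsilon>0$ there is a locally invariant graph $v=v_\epsilon(z)$ over a neighborhood of this set. As $\epsilon\to0$, $v_\epsilon\to v_0$ in $C^k$, and the normal bundle of the graph is contracted at a rate which tends to infinity.}

\medskip
These theorems have the following consequences. For the second one, apply Theorem A inside the graph of $v_\epsilon$.
\begin{itemize}
\item[(R1)] If $Y$ realizes $X$, so does every vector field sufficiently $C^k$ close to $Y$ near $N$.
\item[(R2)] In the setting of Theorem B, if the reduced field $F(z,v_0(z))$ realizes $X$, so does the full system for small $\epsilon$.
\end{itemize}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
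A \emph{ring} is a system for $\xi=(\xi_0,\dots,\xi_d)\in\R^{d+1}$, $d\geq1$, of the form
\begin{equation}\label{ring}
\dot\xi_j+P_j(\xi_j)=g_j\dot\xi_{j-1}+Q_j(\xi_{j-1}),\qquad j\in\mathbb Z/(d+1)\mathbb Z.
\end{equation}
Here $g_0=g\in(0,1)$, $g_j=1$ for $j\neq0$, and $P_j,Q_j$ are real quadratic polynomials with positive leading coefficients. Since $g\neq1$, we can solve for $\dot\xi$ and write \eqref{ring} as $\dot\xi=Y(\xi)$.

\begin{prop}\label{prop:ring}
There is a ring which realizes $X$.
\end{prop}

This is proved in Section~\ref{sec:ring}. Fix such a ring $Y$, with flow $\varphi_s$ and normally attracting manifold $N$. From now on constants may depend on it. Let
$$K=K_0\log(2+1/\gamma),\qquad R=K+1/\gamma,$$
where $K_0$ is large. A quantity is \emph{negligible} if it is $O(e^{-cK})$. For any given $C$, the product of $R^C$ and a negligible quantity is negligible once $K_0$ is large enough. We use this only finitely many times.

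For a smooth mean-zero function $V$ put
$$f_V=V'''+VV'+\gamma V,\qquad Lw=-w'''-(Vw)'-\gamma w,\qquad L^*\psi=\psi'''+V\psi'-\gamma\psi.$$
Then $V$ is a steady state of \eqref{eq:kdv} with force $f_V$, and $L$ is the linearization at $V$. The standard energy estimates show that $L$ generates a group on every $\dot H^s$.

\begin{prop}\label{prop:lin}
For large $K_0$ there are smooth real functions $V,q,F,\phi_0,\dots,\phi_d$ of mean zero, and smooth real functions $\psi_0,\dots,\psi_d$ with $\la\psi_i,\phi_j\ra=\delta_{ij}$, which have the following properties. Write $\xi_j(w)=\la\psi_j,w\ra$ and $\Pi w=\sum_j\xi_j(w)\phi_j$.

{\rm (i)} $\|f_V\|\lesssim K^9$, $\|\psi_j\|\lesssim1$, and the $C^3$ norms of all these functions are at most $K^C$.

{\rm (ii)} $\|L\phi_j\|$ and $\|L^*\psi_j\|$ are negligible.

{\rm (iii)} There is $T\in[1,R^C]$ such that $e^{-\gamma T}$ is negligible and
$$\|e^{tL}-\Pi\|_{\dot L^2\to\dot L^2}\leq R^Ce^{-\gamma t},\qquad 0\leq t\leq 2T.$$

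{\rm (iv)} For $\xi$ in a bounded subset of $\C^{d+1}$ and complex valued $\zeta$ with $\|\zeta\|\leq1$,
$$K^{-2}\Big(\la\psi_j,F\ra+\tfrac12\Big\la\psi_j',\big(q+\textstyle\sum_i\xi_i\phi_i+\zeta\big)^2\Big\ra\Big)=Y_j(\xi)+O(K^{-1/2}).$$
\end{prop}

We postpone the proof to Section~\ref{sec:lin}. For small $\delta>0$ and real $\hat f\in\dot L^2$ with $\|\hat f\|<1$, set
\begin{equation}\label{force}
f=f_V-\delta Lq+\delta^2(F+\hat f),\qquad u=V+\delta(q+w).
\end{equation}
These forces form the open set $\mathcal F$. Equation \eqref{eq:kdv} becomes
$$w_t=Lw+\delta\Big(F+\hat f-\tfrac12\partial_x(q+w)^2\Big).$$
Pairing with $\psi_j$, we find that $\frac{d}{dt}\xi(w)=\delta K^2\mathcal Y(w)$, where
\begin{equation}\label{calY}
\mathcal Y_j(w)=K^{-2}\Big(\delta^{-1}\la L^*\psi_j,w\ra+\la\psi_j,F+\hat f\ra+\tfrac12\la\psi_j',(q+w)^2\ra\Big).
\end{equation}
All estimates below are uniform in $\hat f$.

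\begin{lemma}\label{lem:near}
For every $C_1$ there is $C_2$ such that the following holds. If $\delta\leq R^{-C_2}$ and $w_0$ is complex valued, of mean zero, with $\|w_0\|\leq R^{C_1}$, then the solution $w$ with $w(0)=w_0$ exists on $[0,2T]$, depends holomorphically on $w_0$, and satisfies $\|w(t)-e^{tL}w_0\|\leq R^{C_2}\delta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:local} there is $\tau=R^{-C}$ such that, for $t\leq\tau$, the map $(u_0,f)\mapsto u(t)$ is holomorphic and bounded by $R^C$ on the unit ball centered at $(V,f_V)$. Its value at the center is $V$. Its differential there is given by the linearized equation, and hence sends $(q+w_0,-Lq)$ to $q+e^{tL}w_0$. Taylor's formula and the Cauchy estimates give
\begin{equation}\label{onestep}
\|w(t)-e^{tL}w_0\|\leq R^C\delta(1+\|w_0\|)^2,\qquad0\leq t\leq\tau,
\end{equation}
provided the right hand side is at most $1$. For $t\leq2T$, split $[0,t]$ into at most $R^C$ intervals $[t_i,t_{i+1}]$ of length at most $\tau$. Then
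$$w(t)-e^{tL}w_0=\sum_ie^{(t-t_{i+1})L}\big(w(t_{i+1})-e^{(t_{i+1}-t_i)L}w(t_i)\big).$$
By (i) and (iii), $\|e^{sL}\|\leq R^C$ for $s\leq2T$. As long as $\|w(t_i)-e^{t_iL}w_0\|\leq1$ we have $\|w(t_i)\|\leq R^{C+C_1}$. The claim now follows from \eqref{onestep} by induction on $i$.
\end{proof}

\noindent\emph{The flow on the slow time scale.} With the constants of Definition~\ref{def:na}, choose $s_0\geq1$ so large that
$$\theta:=2Ce^{-\beta s_0},\qquad\theta':=2Ce^{\alpha s_0}\geq1\qquad\text{satisfy}\qquad\theta\theta'<1.$$
Choose a bounded neighborhood $D$ of $N$ in $\C^{d+1}$ and a number $B$ such that $\varphi_s$ is defined on $D$, with $|\varphi_s|\leq B-1$ there, for $0\leq s\leq s_0$.

Suppose that $|\xi(w_0)|\leq B$ and $\|(1-\Pi)w_0\|\leq1$. By (ii), the vector $e^{tL}\phi_j-\phi_j=\int_0^te^{sL}L\phi_j\,ds$ has negligible norm for $t\leq2T$. Together with (iii) and Lemma~\ref{lem:near}, this gives a constant $C_3$ such that, for $\delta\leq R^{-C_3}$ and $0\leq t\leq 2T$,
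$$\|(1-\Pi)w(t)\|\leq R^{C_3}\big(e^{-\gamma t}\|(1-\Pi)w_0\|+\delta\big)+O(e^{-cK}).$$
We enlarge $C_3$ so that $K^2T+\|Lq\|+\|F\|\leq R^{C_3}$, and we set
$$\rho=R^{-C_3-1},\qquad\delta=R^{-2C_3-3},\qquad\varsigma=\delta K^2,\qquad t_*=s_0/\varsigma\geq T.$$
Part (c) of the theorem now follows from (i) and \eqref{force}.

If $\|(1-\Pi)w_0\|\leq\rho$, the last estimate bounds $\|(1-\Pi)w(t)\|$ by $1$ on $[0,2T]$ and by $\rho/R$ on $[T,2T]$. We can restart at the times $T,2T,\dots$ as long as $|\xi(w)|\leq B$. Moreover, (i), (ii) and (iv) imply that
\begin{equation}\label{Yclose}
\mathcal Y(w)=Y(\xi(w))+O(K^{-1/2})\quad\text{if }|\xi(w)|\leq B,\ \|(1-\Pi)w\|\leq1.
\end{equation}
If $\xi(w_0)\in D$, Gronwall's inequality gives $\xi(w(t))=\varphi_{\varsigma t}(\xi(w_0))+O(K^{-1/2})$. Thus the bound $|\xi(w)|\leq B$ persists up to the time $t_*$.

We use the coordinates $(\xi,\zeta)$ given by $w=\sum\xi_j\phi_j+\rho\zeta$, $\zeta\in\ker\Pi$. Let $\cS$ denote the time $t_*$ map in these coordinates. We have shown that $\cS$ is holomorphic on $D\times\{\|\zeta\|<1\}$ and that
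\begin{equation}\label{Sclose}
\cS(\xi,\zeta)=(\varphi_{s_0}(\xi),0)+O(K^{-1/2}).
\end{equation}
By the Cauchy estimates, \eqref{Sclose} also holds in $C^{k+1}$ for $\xi$ in a compact subset of $D$ and $\|\zeta\|\leq\frac12$.

\medskip
\noindent\emph{The invariant manifold.} From here on all variables are real. Let $\hat\varphi$ be the time $s_0$ map of a compactly supported vector field which equals $Y$ for $|\xi|\leq B$. Let $\vartheta\in C_c^\infty(D\cap\R^{d+1})$ equal $1$ near $N$, and put
$$\hat\cS(\xi,\zeta)=(\hat\varphi(\xi),0)+\vartheta(\xi)\big(\cS(\xi,\zeta)-(\hat\varphi(\xi),0)\big).$$
Let $\sigma:\R^{d+1}\to\ker\Pi$ satisfy $\|\sigma\|_{C^{k+1}}\leq\frac12$. The first component of $\hat\cS(\xi,\sigma(\xi))$ is a diffeomorphism $C^{k+1}$ close to $\hat\varphi$. Hence $\hat\cS$ maps the graph of $\sigma$ onto the graph of a function whose $C^{k+1}$ norm is $O(K^{-1/2})$. This graph transform contracts the supremum norm, since $\partial_\zeta\hat\cS=O(K^{-1/2})$. By interpolation its iterates converge in $C^k$ to a fixed point, again called $\sigma$, with $\|\sigma\|_{C^k}\lesssim K^{-1/2}$. Write $\hat\cS(\xi,\sigma(\xi))=(\Theta(\xi),\sigma(\Theta(\xi)))$. If $(\xi',\zeta')=\hat\cS(\xi,\zeta)$, then
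\begin{equation}\label{fiber}
|\xi'-\Theta(\xi)|+\|\zeta'-\sigma(\xi')\|\lesssim K^{-1/2}\|\zeta-\sigma(\xi)\|.
\end{equation}

The diffeomorphism $\Theta$ is within $O(K^{-1/2})$ of $\hat\varphi$ in $C^k$. By Theorem A it has an invariant manifold $N'$ which is $C^k$ close to $N$. By the choice of $\theta$ and $\theta'$, we have $\dist(\Theta(\xi),N')\leq\theta\dist(\xi,N')$ near $N'$, and $\Theta^{-1}$ is $\theta'$-Lipschitz in the intrinsic metric of $N'$. Let $\cM$ be the graph of $\sigma$ over $N'$ and put
$$\mathsf d(\xi,\zeta)=\dist(\xi,N')+\|\zeta-\sigma(\xi)\|.$$
Near $\cM$ we have $\hat\cS=\cS$. Thus \eqref{fiber} gives $\mathsf d\circ\cS\leq\theta\,\mathsf d$ on a neighborhood $\mathcal O=\{\mathsf d<\epsilon_0\}$ of $\cM$. In particular, $\cM$ contains every set $E\subset\mathcal O$ with $\cS E=E$.

We identify $\cM$ and $\mathcal O$ with subsets of $\dot L^2$ by \eqref{force}. For small $t>0$ the set $E=U(t)\cM$ lies in $\mathcal O$, and $\cS E=E$ because $\cS=U(t_*)$ commutes with $U(t)$. Hence $U(t)\cM\subset\cM$ for small $t$, and then for all $t\geq0$. On $\cM$ the flow is given by
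$$\dot\xi=\varsigma Y'(\xi),\qquad Y'(\xi):=\mathcal Y\Big(\sum\xi_j\phi_j+\rho\sigma(\xi)\Big),$$
so $Y'$ is tangent to $N'$. By \eqref{Yclose} and the Cauchy estimates, $Y'-Y=O(K^{-1/2})$ in $C^k$ near $N$. Let $\Gamma':M\to N'$ be the composition of $\Gamma$ with the embedding of Theorem A. For large $K_0$ the field $X_f=(\Gamma')^*Y'$ satisfies $\|X_f-X\|_{C^r}<\eps$. Composing $\Gamma'$ with the parametrization of $\cM$ by $N'$ gives $\iota$, and proves (a).

In the proof of (b) the constants may depend on all parameters. Let $p\in\mathcal O$, and let $m_i\in\cM$ be a point nearest to $\cS^ip$. Since $\mathsf d$ is comparable to the distance to $\cM$, both $\|\cS^ip-m_i\|$ and $\|\cS m_i-m_{i+1}\|$ are $O(\theta^i\mathsf d(p))$. For $i\geq j$ it follows that
$$\|\cS^{j-i}m_i-\cS^{j-i-1}m_{i+1}\|\lesssim(\theta')^{i-j}\theta^i\,\mathsf d(p),$$
where the inverses are taken on $\cM$. As $\theta\theta'<1$, the limit $m=\lim_i\cS^{-i}m_i$ exists and $\|\cS^jm-m_j\|\lesssim\theta^j\mathsf d(p)$. This is (b) at the times $jt_*$. The intermediate times follow because $U(t)$, $t\leq t_*$, is uniformly Lipschitz on bounded sets, by Lemma~\ref{lem:local} and the energy inequality. Since $\gamma_0$ was arbitrary, the proof is complete. \qed

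\section{Proof of Proposition~\ref{prop:lin}}\label{sec:lin}
We write
$$H=-\partial_x^2-V,\qquad A=\partial_xH=L+\gamma,\qquad\cE(v,w)=\int_\T(v'w'-Vvw)\,dx,$$
and $\cE(w)=\cE(w,w)$. If $H\Psi'=\lambda\Psi$, then $A\Psi'=\lambda\Psi'$. A function is called negligible if its $C^2$ norm is.

\subsection{A single well}
A \emph{profile} is a smooth, even, positive function $\chi$ on $\R$ with $\int\chi=1$, which is a multiple of $e^{-|y|}$ outside some interval $(-y_0,y_0)$. Profiles form a convex set, on which $\int\chi^3$ takes arbitrarily small and arbitrarily large values. Hence $\int\chi^3$ takes every positive value.

Given $\chi$, let $I(y)=\int_{-\infty}^y\chi$, choose an even $\eta\in C_c^\infty(-y_0,y_0)$ with $\int\eta\chi^2=1$, and put
$$H_\nu=-\partial_y^2+1-W,\qquad W=1-\chi''/\chi-\nu\eta.$$
The function $W$ is supported in $[-y_0,y_0]$. Since $H_0\chi=0$ and $\chi>0$, zero is the lowest eigenvalue of $H_0$, and it is simple and isolated. Therefore, for small $\nu$,
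\begin{equation}\label{gap}
\int_\R vH_\nu v\,dy\geq c\int_\R v^2dy\qquad\text{whenever}\quad\int_\R v\chi\,dy=0.
\end{equation}
For small $\lambda$, let $\mu_0=\lambda+O(\lambda^3)$ and $\mu_\pm=\pm1+O(\lambda)$ be the roots of $\mu-\mu^3=\lambda$.

\begin{lemma}\label{lem:well}
Let $h_-\neq h_+$ be real numbers. For small $\lambda$ there are
\begin{equation}\label{nu}
\nu=\frac\lambda2\,\frac{h_++h_-}{h_+-h_-}+O(\lambda^2)
\end{equation}
and a solution of $H_\nu\Psi'=\lambda\Psi$ such that $\Psi=h_\pm e^{\mu_0y}+c_\pm e^{\mu_\mp y}$ for $\pm y\geq y_0$. The numbers $c_\pm$ and the function $\Psi$ depend smoothly on $\lambda$, and $\Psi=h_-+(h_+-h_-)I$ when $\lambda=0$.
\end{lemma}
\begin{proof}
Continue the expression prescribed for $y\leq-y_0$ as a solution up to $y_0$. Matching it there with the second expression, together with two derivatives, gives three equations for $(c_-,c_+,\nu)$. When $\lambda=0$ they are solved by $\nu=0$ and $\Psi=h_-+(h_+-h_-)I$. An element $(\dot c_-,\dot c_+,\dot\nu)$ of the kernel of the linearized equations yields a function $\dot\Psi$, equal to $\dot c_\pm e^{-|y|}$ for $\pm y\geq y_0$, with
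$$H_0\dot\Psi'+\dot\nu(h_+-h_-)\eta\chi=0.$$
Pairing with $\chi$ gives $\dot\nu=0$. Then $\dot\Psi'$ is a multiple of $\chi$ with integral zero, so $\dot\Psi=0$. Thus the implicit function theorem applies.

Pairing the equation for $\Psi$ with $\chi$ gives $\nu\int\eta\chi\Psi'=\lambda\int\chi\Psi$. When $\lambda=0$ these integrals equal $h_+-h_-$ and $(h_++h_-)/2$, which proves \eqref{nu}.
\end{proof}

We call $(h_-,h_+)$ the \emph{heights} of $\Psi$. Since $W$ is even, $\Psi(-y)$ solves the equation with the same $\nu$, with $-\lambda$ in place of $\lambda$, and with the heights interchanged. From now on $\lambda=\gamma K^{-3}$. For $|y|\lesssim K$ the lemma gives
\begin{equation}\label{wellasym}
\Psi=h_-+(h_+-h_-)I+O(K^{-2}),\qquad\Psi'=(h_+-h_-)\chi+O(K^{-3}).
\end{equation}

\subsection{The potential and its approximate eigenfunctions}
Place equally spaced points on $\T$, with spacing $\ell$, in the cyclic order
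$$a_d,\ b_d,\ a_{d-1},\ b_{d-1},\ \dots,\ a_1,\ b_1,\ a_0,\ a_*,\ x_*,\ b_0.$$
Thus $b_j$ is followed by $a_{j-1}$ for every $j$ modulo $d+1$. The $2d+3$ points other than $x_*$ are the \emph{wells}. To each well $p$ we attach a profile $\chi_p$. The numbers $m_p=\int\chi_p^3$ will be chosen in Subsection~\ref{sub:red}, and they depend only on the ring. We apply Lemma~\ref{lem:well} with heights
$$(0,1)\text{ at }a_j,\qquad(1,0)\text{ at }b_j,\qquad(1,1/g)\text{ at }a_*,$$
and obtain $\nu_p$ and $W_p$. By \eqref{nu}, $|\nu_p|\lesssim\lambda$ at all wells, and $\nu_p\gtrsim\lambda$ at the $d+2$ wells $a_0,\dots,a_d,a_*$.

Let $\vartheta\in C_c^\infty(-\ell/4,\ell/4)$ equal $1$ near $0$, with $0\leq\vartheta\leq1$. Define
$$V(x)=-K^2+\sum_{\text{wells }p}K^2W_p(K(x-p))+6\kappa^2\vartheta(x-x_*)\sech^2\kappa(x-x_*).$$
For $\kappa\geq1$ we have $\int V=-2\pi K^2+12\kappa+O(K)$. By continuity we can choose $\kappa=\pi K^2/6+O(K)$ so that $\int V=0$. Then $\|f_V\|\lesssim\kappa^{9/2}\lesssim K^9$.

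Near a well $p$, the function $\Psi(K(x-p))$ solves $H\Psi'=\gamma\Psi$. To the left and to the right of $p$, at a distance at least $\ell/4$, it equals $h_\mp e^{\mu(x-p)}$ up to terms which are negligible with all their derivatives. Here $\mu=K\mu_0=O(K^{-2})$ and $K^2\mu-\mu^3=\gamma$.

Near $x_*$ we have explicit solutions. Put $s=x-x_*$, $\mathsf S=\sech^2\kappa s$, $\mathsf T=\tanh\kappa s$, and $\mathcal L=\partial_s^3+(6\kappa^2\mathsf S-K^2)\partial_s$. Up to a negligible change of the potential, $\mathcal L\Psi=-H\Psi'$ near $x_*$. Direct computation gives
\begin{align*}
\mathcal L e^{\mu s}&=-\gamma e^{\mu s}+6\kappa^2\mu\,\mathsf Se^{\mu s},\\
\mathcal L(\mathsf Te^{\mu s})&=-\gamma\mathsf Te^{\mu s}+\kappa(4\kappa^2+3\mu^2-K^2)\mathsf Se^{\mu s},\\
\mathcal L(e^{i\beta s}\sech\kappa s)&=\big[i\beta(3\kappa^2-\beta^2-K^2)+\kappa(3\beta^2-\kappa^2+K^2)\mathsf T\big]e^{i\beta s}\sech\kappa s.
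\end{align*}
By the first two formulas, $\mathcal L\Psi=-\gamma\Psi$ has the solution
\begin{equation}\label{through}
\Psi=e^{\mu s}\Big(1-\frac{6\kappa\mu}{4\kappa^2+3\mu^2-K^2}\,\mathsf T\Big).
\end{equation}
It satisfies $\Psi=1+O(K^{-2})$ and $\Psi'=O(K^{-2})$. In the third formula we take $\beta>0$ with $3\beta^2=\kappa^2-K^2$, and we put
$$\Psi_*=\vartheta(s)e^{i\beta s}\sech\kappa s,\qquad\omega=2\beta(\kappa^2+\beta^2).$$
Then $H\Psi_*'+i\omega\Psi_*$ is negligible.

We now glue these local solutions. Let $\sum\theta_p^2=1$ be a smooth partition of unity indexed by all the points, including $x_*$, with $\theta_p$ supported in $|x-p|<3\ell/4$. Fix $j$ and go from $a_j$ to $b_j$. At each point we take the local solution for the eigenvalue $\gamma$, using \eqref{through} at $x_*$. We multiply these solutions by constants so that their terms in $e^{\mu x}$ agree on the overlaps, starting with the constant $1$ at $a_j$. The constants are $1+O(K^{-2})$, except at $x_*$ and $b_0$ where they are $1/g+O(K^{-2})$. Summing with the weights $\theta_p^2$ gives a function $\Psi_j$. The local solutions are negligible on the outer sides of $a_j$ and $b_j$, so the cutoffs there do no harm.

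In the same way, the reflected solutions at $b_j$ and $a_{j-1}$, whose heights are $(0,1)$ and $(1,0)$, give a function $\tilde\Psi_j$. By construction,
\begin{equation}\label{quasi}
H\Psi_j'-\gamma\Psi_j\quad\text{and}\quad H\tilde\Psi_j'+\gamma\tilde\Psi_j\quad\text{are negligible.}
\end{equation}
Let $\phi_j=\Psi_j'$ and $\chi_p^K=K\chi_p(K(x-p))\vartheta(x-p)$. By \eqref{wellasym}, uniformly on $\T$,
\begin{equation}\label{shapes}
\begin{aligned}
\phi_j&=\chi^K_{a_j}-g_j^{-1}\chi^K_{b_j}+(g_j^{-1}-1)\chi^K_{a_*}+O(K^{-1}),\\
\tilde\Psi_j'&=\chi^K_{b_j}-\chi^K_{a_{j-1}}+O(K^{-1}).
\end{aligned}
\end{equation}
Since $\int I\chi=\frac12$, the matrix $\mathsf G_{ji}=\la\tilde\Psi_j,\phi_i\ra$ equals $\mathsf G^\infty+O(K^{-1})$, where
$$(\mathsf G^\infty\xi)_j=\tfrac12(\xi_{j-1}-\xi_j/g_j).$$
This matrix is invertible because $g\neq1$. We define $\psi_i=\sum_j(\mathsf G^{-1})_{ij}\tilde\Psi_j$. Then $\la\psi_i,\phi_j\ra=\delta_{ij}$ and $\|\psi_i\|\lesssim1$, and (ii) follows from \eqref{quasi}.

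\subsection{The reduced vector field}\label{sub:red}
Given real numbers $q_p$ and $\mathsf c=(\mathsf c_0,\dots,\mathsf c_d)$, let $q$ be the function $\sum q_p\chi_p^K$ minus its mean, and let $F=\frac12K^2\sum_i(\mathsf G^{-1}\mathsf c)_i\phi_i$. With these definitions (i) holds. By \eqref{shapes},
\begin{multline*}
K^{-2}\Big(\la\tilde\Psi_j,F\ra+\tfrac12\Big\la\tilde\Psi_j',\big(q+\textstyle\sum_i\xi_i\phi_i+\zeta\big)^2\Big\ra\Big)\\
=\tfrac12\Big(\mathsf c_j+m_{b_j}(q_{b_j}-\xi_j/g_j)^2-m_{a_{j-1}}(q_{a_{j-1}}+\xi_{j-1})^2\Big)+O(K^{-1/2}).
\end{multline*}
For the terms containing $\zeta$ we used $\|\tilde\Psi_j'\|_{L^\infty}\lesssim K$ and $\|q\|+\|\phi_i\|\lesssim K^{1/2}$. Applying $\mathsf G^{-1}$, we obtain (iv) for the vector field defined by
$$\dot\xi_j+g_jm_{b_j}(\xi_j/g_j-q_{b_j})^2+g_j\mathsf c_j=g_j\dot\xi_{j-1}+g_jm_{a_{j-1}}(\xi_{j-1}+q_{a_{j-1}})^2.$$
Each of the parameters $m_p>0$, $q_p$, $\mathsf c_j$ occurs in at most one of these equations. We can therefore choose them so that this is the given ring \eqref{ring}.

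\subsection{The linear flow}
It remains to prove (iii). Let $\Psi_\alpha$ run through the functions $\Psi_j$, $\psi_j$, $\Psi_*$, $\overline{\Psi_*}$, and let $\lambda_\alpha$ be $\gamma$, $-\gamma$, $-i\omega$, $i\omega$ respectively. There is $c_0>0$ such that
\begin{equation}\label{resid}
\|H\Psi_\alpha'-\lambda_\alpha\Psi_\alpha\|_{H^2}\lesssim e^{-c_0K}.
\end{equation}

\begin{lemma}\label{lem:coer}
For real $w\in H^1(\T)$ we have
$$\|w\|_{H^1}^2\leq R^C\Big(|\cE(w)|+\sum_\alpha|\la\Psi_\alpha,w\ra|^2\Big).$$
\end{lemma}
\begin{proof}
We first find $d+3$ negative directions. Up to negligible errors, \eqref{resid} and the symmetry of $\cE$ give
$$\cE(\Psi_\alpha',\Psi_{\alpha'}')=\lambda_\alpha\la\Psi_\alpha,\Psi_{\alpha'}'\ra=-\lambda_{\alpha'}\la\Psi_\alpha,\Psi_{\alpha'}'\ra.$$
So this quantity is negligible unless $\lambda_{\alpha'}=-\lambda_\alpha$. In the remaining cases, again up to negligible errors,
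$$\cE(\psi_i',\phi_j)=-\gamma\delta_{ij},\qquad\cE(\Psi_*',\overline{\Psi_*}{}')=-2\omega\beta/\kappa.$$
Let $Z_-$ be the span of the functions $\phi_j+\psi_j'$, $\operatorname{Re}\Psi_*'$ and $\operatorname{Im}\Psi_*'$. Their Gram matrix with respect to $\cE$ differs negligibly from a diagonal matrix with entries $-2\gamma$ and $-\omega\beta/\kappa$. Hence $\dim Z_-=d+3$, and $\cE(z)\leq-R^{-C}\|z\|_{H^1}^2$ on $Z_-$.

Next we show that there are no further negative directions. We use the IMS localization formula
$$\cE(v)=\sum_p\cE(\theta_pv)-\sum_p\|\theta_p'v\|^2.$$
At each well we require that $\theta_pv$ be orthogonal to $\chi_p(K(x-p))$. At $x_*$ we require that $\theta_{x_*}v$ be orthogonal to the bound states of the P\"oschl--Teller operator $-\partial_s^2-6\kappa^2\sech^2\kappa s$ on $\R$, of which there are exactly two. These $2d+5$ conditions define a subspace $Z_0$. By \eqref{gap} and the inequality $\vartheta\leq1$, we have $\cE(v)\geq cK^2\|v\|^2$ on $Z_0$.

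At a well, $H\chi_p^K=K^2\nu_p\,\eta_p(K(x-p))\chi_p^K$ up to a negligible function. Thus $\|H\chi_p^K\|\lesssim\gamma K^{-1/2}$, and $\cE(\chi_p^K)$ differs negligibly from $K^3\nu_p$. Let $e=\sum e_p\chi_p^K$, the sum being over the $d+2$ wells $a_0,\dots,a_d,a_*$. The summands have disjoint supports, and $K^3\nu_p\gtrsim\gamma$ at these wells. Hence, for $v\in Z_0$,
\begin{align*}
\cE(e+v)&\geq c\gamma\sum e_p^2-C\gamma K^{-1/2}\|v\|\sum|e_p|+cK^2\|v\|^2\\
&\gtrsim\gamma\sum e_p^2+K^2\|v\|^2.
\end{align*}
In particular, $e+v=0$ only if all $e_p$ vanish. So the functions $e+v$ form a subspace $Z_+$ of codimension at most $(2d+5)-(d+2)=d+3$. Since $\|z'\|^2\leq\cE(z)+\|V\|_{L^\infty}\|z\|^2$, we have $\cE(z)\geq R^{-C}\|z\|_{H^1}^2$ on $Z_+$.

The spaces $Z_+$ and $Z_-$ intersect trivially, so $H^1=Z_+\oplus Z_-$. Suppose that $v$ is $\cE$-orthogonal to $Z_-$, and write $v=z_+-z_-$ with $z_\pm\in Z_\pm$. Then
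$$\cE(v)=\cE(z_+)-\cE(z_-)\geq R^{-C}\|v\|_{H^1}^2.$$
Finally, write $w=v+z$ with $v$ as above and $z\in Z_-$. Inverting the Gram matrix gives $\|z\|_{H^1}\leq R^C\sum|\cE(\Psi_\alpha',w)|$. Also $\cE(v)\leq|\cE(w)|+R^C\|z\|_{H^1}^2$. By \eqref{resid} we may replace $\cE(\Psi_\alpha',w)$ by $\lambda_\alpha\la\Psi_\alpha,w\ra$, and absorb the error in the left hand side.
\end{proof}

Let $T=c_0K/(4\gamma)$. Then $1\leq T\leq R^C$, and both $e^{-\gamma T}$ and $e^{2\gamma T-c_0K}$ are negligible. Let $w(t)=e^{tA}w_0$ with $w_0\in\dot H^1$ real and $0\leq t\leq2T$. The quantity $\cE(w)$ is conserved, and \eqref{resid} gives
$$\frac d{dt}\la\Psi_\alpha,w\ra=-\lambda_\alpha\la\Psi_\alpha,w\ra+O(e^{-c_0K}\|w\|).$$
Therefore
$$|\la\Psi_\alpha,w(t)\ra|\leq e^{-t\operatorname{Re}\lambda_\alpha}|\la\Psi_\alpha,w_0\ra|+CTe^{2\gamma T-c_0K}\sup_{s\leq t}\|w(s)\|.$$
We insert this in Lemma~\ref{lem:coer} and absorb the last term. Only the $\psi_j$ have $\operatorname{Re}\lambda_\alpha<0$, so
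\begin{equation}\label{growth}
\|e^{tA}w_0\|_{H^1}\leq R^C\Big(\|w_0\|_{H^1}+e^{\gamma t}\sum_j|\la\psi_j,w_0\ra|\Big).
\end{equation}
In particular, $\|e^{tA}(1-\Pi)\|_{\dot H^1\to\dot H^1}\leq R^C$. By \eqref{resid} and \eqref{growth}, the vector
$$e^{tA}\phi_j-e^{\gamma t}\phi_j=\int_0^te^{\gamma s}e^{(t-s)A}(A-\gamma)\phi_j\,ds$$
has negligible $H^1$ norm. This proves the first of the two bounds
\begin{equation}\label{H1}
\|e^{tA}-e^{\gamma t}\Pi\|_{\dot H^1\to\dot H^1}\leq R^C,\qquad\|e^{-tA}-e^{\gamma t}\tilde\Pi\|_{\dot H^1\to\dot H^1}\leq R^C,
\end{equation}
where $\tilde\Pi w=-\sum_j\la\Psi_j,w\ra\psi_j'$. The second one is proved in the same way, with time reversed and the roles of $\Psi_j$ and $\psi_j$ exchanged.

The symplectic form $\Omega(v,w)=\la\partial_x^{-1}v,w\ra$ identifies $\dot H^{-2}$ with the dual of $\dot H^1$. It satisfies
$$\Omega(e^{tA}v,w)=\Omega(v,e^{-tA}w),\qquad\Omega(\Pi v,w)=\sum_j\la\psi_j,v\ra\la\Psi_j,w\ra=\Omega(v,\tilde\Pi w).$$
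By duality, the second bound in \eqref{H1} shows that the first one also holds on $\dot H^{-2}$. By interpolation it holds on $\dot L^2$. Multiplying by $e^{-\gamma t}$ gives (iii). \qed

\section{Proof of Proposition~\ref{prop:ring}}\label{sec:ring}
This section deals only with ordinary differential equations, and its notation is independent of the previous two. Time is denoted by $s$.

\subsection{Scalar equations}
\begin{lemma}\label{lem:scalar}
There are $n$ and a polynomial $\Phi_*$ such that the equation $\eta^{(n)}=\Phi_*(\eta,\dots,\eta^{(n-1)})$, viewed as a vector field on $\R^n$, realizes $X$.
\end{lemma}
\begin{proof}
The first step is Takens' embedding argument \cite{Tak}. After perturbing $X$ by less than $\eps/2$, we may assume that it has finitely many zeros, and that $DX$ has simple eigenvalues at each of them. Let $n=2\dim M+1$, embed $M$ in a Euclidean space, and let $h$ range over the polynomials of degree at most $2n+1$. The $n$-jets of $h$ at two distinct points of $M$ can be prescribed arbitrarily. Put $\Gamma_h=(h,Xh,\dots,X^{n-1}h)$.

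Suppose that $X(p)\neq0$, $p'\neq p$ and $v\in T_pM\setminus\{0\}$. Using coordinates in which $X=\partial_1$ near $p$, we see that the linear maps $h\mapsto\Gamma_h(p)-\Gamma_h(p')$ and $h\mapsto D\Gamma_h(p)v$ are onto $\R^n$. The pairs $(p,p')$ and $(p,v)$ form manifolds of dimension less than $n$. By Sard's theorem, for almost every $h$ none of these vectors vanishes. Almost every $h$ also separates the zeros of $X$, and has $dh$ cyclic for $(DX)^T$ at each zero. Since $d(X^jh)=dh\circ(DX)^j$ at a zero, $\Gamma_h$ is an embedding for almost every $h$.

Let $N=\Gamma_h(M)$, and let $\Phi_0$ be a smooth extension of $X^nh\circ\Gamma_h^{-1}$ to $\R^n$. The field $Y_0=(\eta_1,\dots,\eta_{n-1},\Phi_0(\eta))$ restricts to $(\Gamma_h)_*X$ on $N$. Choose $\alpha$ as in Definition~\ref{def:na}, and any $\beta>k\alpha$. We will correct $\Phi_0$ off $N$ so that the normal bundle is contracted at the rate $\beta$.

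Let $\ell$ be a covector at $p\in N$ which annihilates $T_pN$. Let $\ell(s)$ be the solution of the adjoint equation $\dot\ell=-(DY_0)^T\ell$ along the orbit of $p$, and define
$$\mathcal W_p(\ell)=\int_0^1(1-s)e^{-2\beta s}\,\ell_{n-1}(s)^2\,ds.$$
The adjoint equation reads $\dot\ell_j=-\ell_{j-1}-\ell_{n-1}\partial_j\Phi_0$, with $\ell_{-1}=0$. So if $\ell_{n-1}$ vanishes on $[0,1]$, then so do $\ell_{n-2},\dots,\ell_0$. Hence $\mathcal W$ is a smooth positive definite quadratic form on the conormal bundle of $N$. The weight $\varrho(s)=(1-s)e^{-2\beta s}$ satisfies $\varrho(0)=1$, $\varrho(1)=0$ and $-\varrho'\geq2\beta\varrho$. Therefore, along solutions of the adjoint equation,
$$\frac d{ds}\mathcal W(\ell)\geq2\beta\mathcal W(\ell)-\ell_{n-1}^2.$$
Define a conormal field $\mathsf k$ by requiring $\mathcal W(\mathsf k,\ell)=\ell_{n-1}$ for all conormal $\ell$. Choose a smooth function $\Phi_1$ with $\Phi_1=0$ and $d\Phi_1=\mathsf k$ on $N$. Replacing $\Phi_0$ by $\Phi_0-\Phi_1$ does not change the flow on $N$, and it adds $\ell_{n-1}\mathsf k$ to the right hand side of the adjoint equation. For the new equation,
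$$\frac d{ds}\mathcal W(\ell)\geq2\beta\mathcal W(\ell)-\ell_{n-1}^2+2\ell_{n-1}^2\geq2\beta\mathcal W(\ell).$$
Conormal vectors thus grow at the rate $\beta$, so normal vectors decay at that rate. Finally, we approximate $\Phi_0-\Phi_1$ in $C^k$ near $N$ by a polynomial and use (R1).
\end{proof}

\subsection{Cascades}
A \emph{system} $(F,A)$ is a pair of smooth maps, defined on an open subset of $\R^m\times\R$, $m\geq0$. We read it as
$$\dot z=F(z,u),\qquad v=A(z,u),$$
with input $u$, state $z$ and output $v$. Systems that differ by a linear change of the state variables are identified.

Let $P,Q$ be real polynomials of degree at most two whose quadratic coefficients are nonnegative. They define two kinds of \emph{elements}:
\begin{itemize}
\item[(D)] the dynamic element $\dot z=Q(u)-P(u+z)$, $v=u+z$, for which $\dot v+P(v)=\dot u+Q(u)$;
\item[(S)] the static element $P(v)=Q(u)$, which has no state, with $u$ and $v$ restricted to intervals on which $Q'>0$ and $P'>0$.
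\end{itemize}
A \emph{cascade} is a finite chain of elements, the output of each being the input of the next. Exchanging input and output in an element gives the element with $P$ and $Q$ exchanged. So the inverse of a cascade is again a cascade.

\begin{lemma}\label{lem:close}
Let $(F,A)$ be a cascade and $t>0$. If the vector field
$$\dot u=t^{-1}(A(z,u)-u),\qquad\dot z=F(z,u)$$
realizes $X$, then so does some ring.
\end{lemma}
\begin{proof}
Let $\xi_0=u$, and let $\xi_1,\dots,\xi_d$ be the outputs of the successive elements. Replace each static element $(P_j,Q_j)$ by the dynamic element $(P_j/\epsilon,Q_j/\epsilon)$. In the variables $\xi_0$ and $z_j=\xi_j-\xi_{j-1}$, the new equations are $\epsilon\dot z_j=Q_j(\xi_{j-1})-P_j(\xi_j)$. Their Jacobian with respect to the new variables is triangular, with diagonal entries $-P_j'(\xi_j)<0$, and the reduced field is the given one. By (R2) we may assume that all elements are dynamic.

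The equations are then \eqref{ring} with $g=0$ and $P_0(\xi)=Q_0(\xi)=\xi/t$. By (R1) we can increase $g$ and the quadratic coefficients slightly, so that they become positive.
\end{proof}

We call a system $(F,A)$ on $\R^m\times\R$ \emph{infinitesimal} if for all small $t>0$ there are cascades $(F_t,u+tA_t)$ such that $(F_t,A_t)\to(F,A)$ as $t\to0$. Convergence of systems always means $C^\infty$ convergence on compact sets, each compact set being eventually contained in the domain.

\begin{lemma}\label{lem:closure}
Limits of infinitesimal systems are infinitesimal. If $(F,A)$ and $(G,B)$ are infinitesimal, with states $a$ and $b$, then so are the following systems.

{\rm (i)} $\dot a=F(a,u)$, $\dot b=G(b,u)$, with output $c_1A+c_2B$, for any $c_1,c_2\in\R$.

{\rm (ii)} $\dot a=F(a,u)$, $\dot b=G(b,u)$, $\dot{\hat a}=F_a\hat a+F_uB$, $\dot{\hat b}=G_b\hat b+G_uA$, with output
$$(B_b\hat b+B_uA)-(A_a\hat a+A_uB).$$
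\end{lemma}
\begin{proof}
The first claim follows by a diagonal argument. Rescaling $t$ multiplies the output by a positive constant. Inverting the cascades changes its sign, and the factor zero is obtained as a limit. Connecting two cascades in series adds the outputs. This proves (i).

For (ii), connect in series the two cascades for $(F,A)$ and $(G,B)$, and then their inverses in the same order. With states $a,b,a',b'$, the signals $u,u_1,\dots,u_4$ satisfy
\begin{align*}
u_1&=u+tA_t(a,u),&\dot a&=F_t(a,u),\\
u_2&=u_1+tB_t(b,u_1),&\dot b&=G_t(b,u_1),\\
u_2&=u_3+tA_t(a',u_3),&\dot a'&=F_t(a',u_3),\\
u_3&=u_4+tB_t(b',u_4),&\dot b'&=G_t(b',u_4).
\end{align*}
We change the state variables by $a'=a+t\hat a$, $b'=b-t\hat b$. As functions of $(a,b,\hat a,\hat b,u)$, we then have $(u_3-u)/t\to B$ and $(u_1-u_4)/t\to A$. It follows that the equations for $\hat a$ and $\hat b$ converge to those in (ii). Moreover,
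$$\frac{u_4-u}{t^2}=\frac{B_t(b,u_1)-B_t(b',u_4)}t-\frac{A_t(a',u_3)-A_t(a,u)}t$$
converges to the output in (ii). Writing the difference quotients as integrals of derivatives shows that all these limits hold in $C^\infty$ on compact sets. Taking $t^2$ as the new parameter finishes the proof.
\end{proof}

\subsection{The Lie algebra generated by cascades}
Fix $\Lambda>0$ and let $Ju(s)=\int_0^\infty e^{-\Lambda s'}u(s-s')\,ds'$. We call $(F,A)$ \emph{triangular} if $A$ is a polynomial and each $F_i+\Lambda z_i$ is a polynomial in $u,z_1,\dots,z_{i-1}$. For a bounded Borel input $u$ on $\R$, a triangular system has a unique bounded state $z[u]$. This defines an operator $u\mapsto A(z[u],u)$.

Let $\fg$ be the set of operators of triangular infinitesimal systems. The constructions (i) and (ii) of Lemma~\ref{lem:closure} preserve triangular systems. In (ii), $\hat a$ is the derivative of $a[u]$ in the direction of the output of $(G,B)$, and similarly for $\hat b$. So $\fg$ is a vector space which is closed under the bracket
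$$[\mathcal G_1,\mathcal G_2](u)=D\mathcal G_2(u)\,\mathcal G_1(u)-D\mathcal G_1(u)\,\mathcal G_2(u).$$

\begin{lemma}\label{lem:lie}
For every polynomial $\Phi$, the operator $\Phi(u,Ju,\dots,J^{n-1}u)$ belongs to $\fg$.
\end{lemma}
\begin{proof}
\emph{Step 1: $u^b\in\fg$ for all $b\geq0$.} For $b\leq2$, use the static element $v=u+tu^b$. For $b=3$, put $\sigma=t^{1/3}$ and connect the static elements
$$v+\sigma v^2=u+(\sigma+\sigma^2)u^2,\qquad w+\sigma^2w^2=v.$$
Then $v=u+\sigma^2u^2-2\sigma^3u^3+O(\sigma^4)$, and so $w=u-2tu^3+O(t^{4/3})$. The higher powers follow from $[u^2,u^b]=(b-2)u^{b+1}$.

\emph{Step 2: $J^j(u^b)\in\fg$ for $j\geq1$ and $b\leq2$.} Take the dynamic element with $P(v)=\Lambda_iv$, $Q(u)=\Lambda_iu+tu^b$, and put $z=t\zeta_i$. This shows that $\dot\zeta_i=-\Lambda_i\zeta_i+u^b$, with output $\zeta_i$, is infinitesimal. We combine $j$ such systems with distinct $\Lambda_1,\dots,\Lambda_j$, using Lemma~\ref{lem:closure}(i). The change of variables
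$$z_i=\sum_{l\leq i}\zeta_l\prod_{l'\leq i,\ l'\neq l}(\Lambda_{l'}-\Lambda_l)^{-1}$$
turns the equations into $\dot z_1=-\Lambda_1z_1+u^b$ and $\dot z_i=-\Lambda_iz_i+z_{i-1}$ for $i\geq2$. We take $z_j$ as the output and let all $\Lambda_i$ tend to $\Lambda$.

\emph{Step 3: $E_{a,b}:=u^aJ^j(u^b)\in\fg$ for all $a,b\geq0$ and $j\geq1$.} For $b=0$ this is Step 1. We have
\begin{equation}\label{witt}
[u^{m+1},E_{a,b}]=(a-m-1)E_{a+m,b}+bE_{a,b+m}.
\end{equation}
Step 2, and \eqref{witt} with $(m,a,b)=(1,0,1)$, settle the case $a+b\leq2$. Let $\nu\geq3$, assume the claim for $a+b<\nu$, and let $e_b$ be the class of $E_{\nu-b,b}$ modulo $\fg$. Taking $m=1$ and $m=2$ in \eqref{witt}, we obtain
$$(\nu-b-3)e_b+be_{b+1}=0\quad(1\leq b\leq\nu-1),\qquad(\nu-6)e_1+e_3=0.$$
The first relations give $2e_3=(\nu-4)(\nu-5)e_1$. With the last one this gives $(\nu^2-7\nu+8)e_1=0$. This quadratic has no integer root. Hence $e_1=0$, and then $e_b=0$ for all $b$.

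\emph{Step 4.} Let $\mathcal P$ be the space of polynomials $\Phi(y_0,y_1,\dots)$ such that the operator $J^i\Phi(u,Ju,\dots)$ is in $\fg$ for every $i\geq0$. By Steps 1 and 3 it contains all powers of $y_0$. With $D_j=\sum_ly_{l+j}\partial_{y_l}$ we have
$$[J^ju,J^i\Phi]=J^i(D_j\Phi)-J^{i+j}\Phi,$$
so $D_j\mathcal P\subset\mathcal P$ for $j\geq1$. If $a\geq1$ and $l_1,\dots,l_m\geq1$, then $D_j(y_0^ay_{l_1}\cdots y_{l_m})$ is the sum of $ay_0^{a-1}y_jy_{l_1}\cdots y_{l_m}$ and of monomials with only $m$ factors different from $y_0$. By induction on $m$, every monomial belongs to $\mathcal P$.
\end{proof}

\subsection{End of the proof}
Let $\Phi_*$ be given by Lemma~\ref{lem:scalar}, with flow $\varphi_s$, manifold $N$ and rates $\alpha,\beta$. The derivatives of $\varphi_{-s}$ along $N$ grow at most exponentially. So we can choose $\Lambda>2\beta$ such that $\|\varphi_{-s}|_N\|_{C^k}\leq Ce^{\Lambda s/2}$ for $s\geq0$. In the coordinates $y_l=(\partial_s+\Lambda)^{n-1-l}\eta$, $0\leq l\leq n-1$, the scalar equation becomes
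\begin{equation}\label{chain}
\dot y_0=\Phi(y),\qquad\dot y_l=-\Lambda y_l+y_{l-1}\quad(1\leq l\leq n-1),
\end{equation}
where $\Phi$ is a polynomial.

By Lemma~\ref{lem:lie} there is a triangular infinitesimal system $(F,A)$ whose operator is $\Phi(u,Ju,\dots,J^{n-1}u)$. We add to it zero times the system for $J^{n-1}u$ from Step 2. We may then assume that $z=(y_1,\dots,y_{n-1},z')$, where the $y_l$ obey the equations in \eqref{chain} with $y_0=u$. Put $E(z,u)=A(z,u)-\Phi(y)$. Then
\begin{equation}\label{Ezero}
E(z[u],u)=0\qquad\text{for every bounded input }u.
\end{equation}
We compare the two vector fields
$$Y_1:\ \dot u=\Phi(y),\ \dot z=F(z,u);\qquad\qquad Y_2:\ \dot u=A(z,u),\ \dot z=F(z,u).$$

The field $Y_1$ is a skew product over \eqref{chain}. For $p\in N$ let $Z(p)=z[u](0)$, where $u(s)$ is the component $y_0$ of $\varphi_s(p)$. Each component of $Z$ has the form $\int_0^\infty e^{-\Lambda s}f_i(\varphi_{-s}p)\,ds$, where $f_i$ is a polynomial in $y_0$ and the previous components. By the choice of $\Lambda$, $Z$ is of class $C^k$. The points $(y_0(p),Z(p))$ form an invariant manifold $\tilde N$ of $Y_1$, which is a graph over $N$. Along bounded orbits, the solutions of $\dot{\hat z}=F_z\hat z$ are $O(e^{-\Lambda s/2})$, because $F_z$ is triangular with diagonal $-\Lambda$. The directions $z'$ form an invariant subbundle of the normal bundle of $\tilde N$, and the quotient is the normal bundle of $N$. Since $\Lambda/2>\beta$, the manifold $\tilde N$ is normally attracting for $Y_1$ with the rates $\alpha,\beta$.

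By \eqref{Ezero}, $Y_2=Y_1$ on $\tilde N$. Let $(\hat u,\hat z)$, $s\geq0$, solve the variational equation of $Y_2$ along an orbit in $\tilde N$. Write $\hat z=\hat z^0+\hat z^1$, where
$$\dot{\hat z}^0=F_z\hat z^0,\quad\hat z^0(0)=\hat z(0),\qquad\dot{\hat z}^1=F_z\hat z^1+F_u\hat u,\quad\hat z^1(0)=0.$$
Differentiating \eqref{Ezero} in the direction $\hat u\mathbf 1_{[0,s_1]}$, with $s_1$ arbitrary, gives $E_z\hat z^1+E_u\hat u=0$. Therefore
$$E_z\hat z+E_u\hat u=E_z\hat z^0=O\big(e^{-\Lambda s/2}|\hat z(0)|\big).$$
Thus $(\hat u,\hat z)$ solves the variational equation of $Y_1$ with a forcing term of this size. By Duhamel's formula in the normal bundle, its normal component is $O(e^{-\beta s})$, with a constant proportional to the initial data. Hence $\tilde N$ is normally attracting for $Y_2$, and $Y_2$ realizes $X$.

Finally, let $(F_t,u+tA_t)$ be cascades with $(F_t,A_t)\to(F,A)$. The vector field attached to them in Lemma~\ref{lem:close} is $\dot u=A_t(z,u)$, $\dot z=F_t(z,u)$. It converges to $Y_2$, so by (R1) it realizes $X$ for small $t$. Lemma~\ref{lem:close} now gives a ring which realizes $X$. \qed

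\section{Proof of Corollary~\ref{cor:chaos}}
Let $\Sigma\subset M$ be a hyperbolic attractor of $X$, that is, a transitive, asymptotically stable, compact hyperbolic set. By the structural stability of hyperbolic sets \cite[Chapter 18]{KH}, every vector field sufficiently $C^1$ close to $X$ has a hyperbolic attractor orbit equivalent to $\Sigma$. We apply Theorem~\ref{thm:main} with $r=1$ and small $\eps$, and we let $\Sigma_f$ be this attractor for $X_f$. Since $\mathcal F$ is open, it contains trigonometric polynomials.

By part (a), $\iota(\Sigma_f)$ is compact, invariant, and orbit equivalent to $\Sigma$. Suppose that $u_0$ is close to $\iota(\Sigma_f)$. By part (b) at $t=0$, the point $u_1\in\cM$ is also close to this set. Hence $U(t)u_1$ stays close to it and converges to it. By part (b) again, the same holds for $U(t)u_0$. So $\iota(\Sigma_f)$ is asymptotically stable in $\dot L^2$.

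For the last assertion, let $X$ be the suspension flow of a hyperbolic automorphism of the torus of dimension $m-1$, and let $\Sigma=M$. Then $X_f$ generates a transitive Anosov flow. Such a flow has positive topological entropy and a dense set of periodic orbits \cite{KH}. Since $\cM\subset\mathcal A$, the corollary follows. \qed

\begin{thebibliography}{99}

\bibitem{Bou} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. Part II: The KdV equation}, Geom. Funct. Anal. 3 (1993), 209--262.

\bibitem{CR} M.~Cabral and R.~Rosa, \emph{Chaos for a damped and forced KdV equation}, Phys. D 192 (2004), 265--278.

\bibitem{Cad} M.~Cadiot, \emph{The Navier--Stokes equations are chaotic}, arXiv:2612.09214.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$}, J. Amer. Math. Soc. 16 (2003), 705--749.

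\bibitem{DP} E.~N.~Dancer and P.~Pol\'a\v cik, \emph{Realization of vector fields and dynamics of spatially homogeneous parabolic equations}, Mem. Amer. Math. Soc. 140 (1999).

\bibitem{ET} M.~B.~Erdo\u gan and N.~Tzirakis, \emph{Long time dynamics for forced and weakly damped KdV on the torus}, Commun. Pure Appl. Anal. 12 (2013), 2669--2684; arXiv:1108.3358.

\bibitem{Fen1} N.~Fenichel, \emph{Persistence and smoothness of invariant manifolds for flows}, Indiana Univ. Math. J. 21 (1971), 193--226.

\bibitem{Fen2} N.~Fenichel, \emph{Geometric singular perturbation theory for ordinary differential equations}, J. Differential Equations 31 (1979), 53--98.

\bibitem{Ghi} J.-M.~Ghidaglia, \emph{Weakly damped forced Korteweg--de Vries equations behave as a finite dimensional dynamical system in the long time}, J. Differential Equations 74 (1988), 369--390.

\bibitem{Gou} O.~Goubet, \emph{Asymptotic smoothing effect for weakly damped forced Korteweg--de Vries equations}, Discrete Contin. Dynam. Systems 6 (2000), 625--644.

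\bibitem{Gou2} O.~Goubet, \emph{Analyticity of the global attractor for damped forced periodic Korteweg--de Vries equation}, J. Differential Equations 264 (2018), 3052--3066.

\bibitem{HPS} M.~W.~Hirsch, C.~C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{JST} M.~S.~Jolly, T.~Sadigov and E.~S.~Titi, \emph{Determining form and data assimilation algorithm for weakly damped and driven Korteweg--de Vries equation: Fourier modes case}, arXiv:1510.02730.

\bibitem{KKS} T.~Kapitula, P.~G.~Kevrekidis and B.~Sandstede, \emph{Counting eigenvalues via the Krein signature in infinite-dimensional Hamiltonian systems}, Phys. D 195 (2004), 263--282.

\bibitem{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{Kom} V.~Komornik, \emph{Rapid boundary stabilization of linear distributed systems}, SIAM J. Control Optim. 35 (1997), 1591--1613.

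\bibitem{Li} Y.~C.~Li, \emph{Chaos in partial differential equations}, arXiv:math/0205114.

\bibitem{LW} Y.~Li and Y.~Wu, \emph{Global attractor for weakly damped forced KdV equation in low regularity on $\T$}, arXiv:0910.4652.

\bibitem{Pol} P.~Pol\'a\v cik, \emph{Complicated dynamics in scalar semilinear parabolic equations in higher space dimension}, J. Differential Equations 89 (1991), 244--271.

\bibitem{SK} K.~Sawada and T.~Kotera, \emph{A method for finding $N$-soliton solutions of the K.d.V. equation and K.d.V.-like equation}, Progr. Theoret. Phys. 51 (1974), 1355--1367.

\bibitem{Shan} M.~Shan, \emph{Global attractors for the weakly damped forced periodic KdV equation in $H^{-1}$}, arXiv:2611.40485.

\bibitem{Tak} F.~Takens, \emph{Detecting strange attractors in turbulence}, in Lecture Notes in Math. 898, Springer, 1981, 366--381.

\bibitem{Tsu} K.~Tsugawa, \emph{Existence of the global attractor for weakly damped, forced KdV equation on Sobolev spaces of negative index}, Commun. Pure Appl. Anal. 3 (2004), 301--318.

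\bibitem{TZ} D.~Turaev and S.~Zelik, \emph{Homoclinic bifurcations and dimension of attractors for damped nonlinear hyperbolic equations}, Nonlinearity 16 (2003), 2163--2198.

\bibitem{Vak1} S.~Vakulenko, \emph{Navier--Stokes equations under Marangoni boundary conditions generate all hyperbolic dynamics}, arXiv:1511.02047.

\bibitem{Vak2} S.~Vakulenko, \emph{Strange attractors for Oberbeck--Boussinesq model}, arXiv:1901.01254.

\bibitem{WZ} D.~Wilczak and P.~Zgliczy\'nski, \emph{Symbolic dynamics for Kuramoto--Sivashinsky PDE on the line: a computer-assisted proof}, arXiv:1710.00329.

\bibitem{Yang} X.~Yang, \emph{Global attractor for the weakly damped forced KdV equation in Sobolev spaces of low regularity}, NoDEA Nonlinear Differential Equations Appl. 18 (2011), 273--285.

\end{thebibliography}
\end{document}
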